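# Global existence and scattering in three-dimensional nonlinear thermoelasticity without a null condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu and Zhou recently proved small-data global existence for a quadratic model of isotropic thermoelasticity on $\mathbb R^3$, assuming a null condition on the stored energy. We remove the null condition. Our theorem covers the full nonlinear equations of every homogeneous isotropic material that is stable at equilibrium and has nonzero thermal expansion. The data need only be small in an $H^4$ space with angular regularity, with no radial weight and no $L^p$ assumption for $p<2$. The highest-order energy stays bounded, and the solution converges to a free shear wave.

## 1. Introduction and results

The displacement $u$ and temperature $1+\vartheta$ of a thermoelastic body filling $\mathbb R^3$ satisfy
$$
\partial_t^2u=\operatorname{div}\partial_GW(\nabla u,\vartheta),\qquad
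(1+\vartheta)\,\partial_t\eta(\nabla u,\vartheta)=\operatorname{div}\big(K(\nabla u,\vartheta)\nabla\vartheta\big).\tag{1}
$$
Here $(\nabla u)_{il}=\partial_lu_i$. The free energy $W$, entropy $\eta$ and conductivity matrix $K$ are smooth functions of $(G,\vartheta)$ near $0$. Thermodynamics gives $\eta=-\partial_\vartheta W$, but we do not need this relation. We make two assumptions.

**(H1)** There are constants $c_0,c_1,c_2,k_0>0$ and $\gamma_1,\gamma_2$ with $\gamma_1\gamma_2>0$ such that
$$
\partial_G^2W(0)(a\otimes\xi,a\otimes\xi)=c_2^2|a|^2|\xi|^2+(c_1^2-c_2^2)(a\cdot\xi)^2,
$$
$$
\partial_\vartheta\partial_GW(0)=-\gamma_1I,\quad \partial_G\eta(0)=\gamma_2I,\quad\partial_\vartheta\eta(0)=c_0,\quad K(0)=k_0I .
$$

**(H2)** $\partial_G^3W(0)(a\otimes\xi,a\otimes\xi,a\otimes\xi)=0$ whenever $a\cdot\xi=0$.

For an isotropic material the identities in (H1) are automatic, with $\gamma_1=\gamma_2$. The inequalities express strong ellipticity, positive specific heat, positive conductivity and nonzero thermal expansion.

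**Condition (H2) holds for every isotropic material.** Objectivity and isotropy give $W(RGR^T,\vartheta)=W(G,\vartheta)$ for $R\in SO(3)$. If $a\perp\xi$, the rotation by $\pi$ about $\xi$ sends $a\otimes\xi$ to $-a\otimes\xi$, so the cubic form vanishes there. This degeneracy of shear waves is well known in elastodynamics [1, 9].

### Previous results

Racke [8] proved small-data global existence for nonlinearities that are cubic apart from a quadratic term involving the temperature. Ponce and Racke [7] allowed quadratic terms, but not purely elastic ones.

The best result known to us is that of Xu and Zhou [11]. They treat a quadratic truncation of the isotropic system under the null condition $d_2=0$, which excludes the term $(\operatorname{div}u)|\operatorname{curl}u|^2$ from the energy. Their data have at least nine derivatives with respect to translations, rotations and scaling, and the curl-free and thermal data satisfy $L^{6/5}$ conditions. Their bound for the highest energy grows like $t^{C\varepsilon+\delta}$.

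### New results

Let $Z=(\partial_1,\partial_2,\partial_3,\Omega_1,\Omega_2,\Omega_3)$ be the generators of translations and rotations. They act on tensor fields as Lie derivatives; for instance, $\Omega_iu=(e_i\times x)\cdot\nabla u-e_i\times u$. They commute with $\nabla$, $\operatorname{div}$ and radial Fourier multipliers. They also commute with the projections $\mathbb P$ and $\mathbb Q=1-\mathbb P$ onto divergence-free and curl-free fields. Write $\partial=(\partial_t,\nabla)$ and
$$
\|f\|_N=\sum_{|\alpha|\le N}\|Z^\alpha f\|_{L^2},\qquad U=(\partial u,\vartheta),
$$
$$
u^s=\mathbb Pu,\qquad U^s=(\partial u^s,0),\qquad U^d=U-U^s .
$$

**Theorem 1.** *Assume (H1) and (H2), and let $N\ge4$ be an integer. There are $\varepsilon_0,C>0$ such that, if $\varepsilon:=\|U(0)\|_N\le\varepsilon_0$, then (1) has a unique global classical solution with $U\in C([0,\infty);H^N)$. It satisfies*
$$
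\sup_{t\ge0}\|U(t)\|_N^2+\int_0^\infty\Big(\|\nabla\vartheta\|_N^2+\|\nabla U^d\|_{N-1}^2+\|U\|_{L^\infty}^2\Big)dt\le C\varepsilon^2.\tag{2}
$$
*Moreover, there is a divergence-free solution $u_+$ of $\partial_t^2u_+=c_2^2\Delta u_+$ such that*
$$
\lim_{t\to\infty}\|U(t)-(\partial u_+(t),0)\|_{N-1}=0,\qquad \|\partial(u_+-u^s)(0)\|_{L^2}\le C\varepsilon^2 .
$$

For localized data, the energies containing the scaling field are also bounded at top order.

**Theorem 2.** *Assume (H1), (H2), $N\geq4$ and Schwartz data. Let $\Gamma=(Z,\partial_t,t\partial_t+x\cdot\nabla)$ and $\mathcal E(t)=\sum_{|\alpha|\le N}\|\Gamma^\alpha U(t)\|_{L^2}$. If $\mathcal E(0)$ is sufficiently small, then $\mathcal E(t)\le C\mathcal E(0)$ for all $t\geq0$.*

The system of [11] is the case of (1) in which $\eta=\log(1+\vartheta)+\operatorname{tr}G$, $K=k(1-\vartheta)I$ and
$$
W=\tfrac{c_2^2}2|G|^2+\tfrac{c_1^2-c_2^2}2(\operatorname{tr}G)^2+(\vartheta^2-\vartheta)\operatorname{tr}G+\tfrac13g^{ijk}_{lmn}G_{il}G_{jm}G_{kn}+\tfrac\vartheta2g^{ij}_{lm}G_{il}G_{jm},
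$$
with isotropic tensors $g$. It satisfies (H1) and (H2) for every value of $d_2$. The smallness condition of [11] implies that $\|U(0)\|_6$ is small. Thus Theorem 1 contains the global existence statement of [11] and removes its null condition.

The coupling hypothesis cannot be dropped. If $W=W_0(G)+W_1(\vartheta)$, then $u$ solves the equations of pure elasticity, where arbitrarily small radial data can lead to blow-up [3].

### Method

The proof uses no pointwise decay in time. Rotations give spatial decay, which we combine with local energy estimates as in [5, 6]. Dissipation of $U^d$ is recovered from cross terms as in [4, 11]. The Helmholtz decomposition is also used in [7, 11, 12].

Two further ingredients close the argument. First, dissipation and a trace inequality give $|x|U^d\in L^4_tL^\infty_x$. This makes $U^d$ a short-range coefficient for shear waves, whatever the form of the interaction. Second, we control the top-order shear interaction by Alinhac's ghost weight [2], with weights built from the solution itself.

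For scalar quasilinear wave equations with the null condition, global existence from angular regularity alone was recently proved by Zhang and Zhou [13], using a div-curl lemma.

## 2. Structure of the equations

Write $r=|x|$, $\omega=x/r$, $\langle r\rangle=(1+r^2)^{1/2}$, $\Box=\partial_t^2-\Delta$ and $V=(\nabla u,\vartheta)$. Put $|Z^{\le k}f|=\sum_{|\alpha|\le k}|Z^\alpha f|$. The angular gradient $\nabla_\perp=\nabla-\omega\partial_r$ satisfies $|\nabla_\perp f|\lesssim\langle r\rangle^{-1}|Z^{\le1}f|$. The symbol $A(V)[\,\cdots]$ denotes any multilinear expression whose coefficients are smooth in $V$.

After multiplying $t$ and $\vartheta$ by suitable constants, the first equation of (1) becomes
$$
\Box u-\lambda\nabla\operatorname{div}u+\gamma\nabla\vartheta=\operatorname{div}\Sigma(V),\qquad \Sigma=\partial_G\widetilde W.\tag{3}
$$
Here $\gamma>0$, $\lambda=c^2-1$ and $c=c_1/c_2$. The function $\widetilde W$ is the rescaled $W$ minus its second-order Taylor polynomial. The scaling of $\vartheta$ is chosen so that the second equation contains the same $\gamma$:
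$$
\partial_t(\vartheta+n)-\kappa\Delta\vartheta+\gamma\operatorname{div}u_t=\operatorname{div}\Phi+\Psi,\qquad\kappa>0,\tag{4}
$$
where $n=A(V)[V,V]$, $\Phi=A(V)[V,\nabla\vartheta]$ and $\Psi=A(V)[\nabla\vartheta,\nabla\vartheta]$. Solving (4) for $\vartheta_t$ gives
$$
\vartheta_t-\kappa\Delta\vartheta+\gamma\operatorname{div}u_t=g:=A(V)[V,\nabla^2\vartheta]+A(V)[V,\nabla u_t]+A(V)[\nabla\vartheta,\nabla V].\tag{5}
$$
We use (4) at low frequencies and (5) at high frequencies.

**Lemma 3.** *The cubic Taylor term of $\widetilde W(G,0)$ has the form*
$$
W_3(G)=(\operatorname{tr}G)\,q(G)+\tfrac16\mathcal T(G,G,G),
$$
*where $q$ is quadratic, $\mathcal T$ is symmetric and trilinear, and $\mathcal T(a\otimes\xi,a'\otimes\xi,a''\otimes\xi)=0$ for all $a,a',a'',\xi$.*

*Proof.* Let $P(a,\xi)=W_3(a\otimes\xi)$. Division in the variable $a_1$ gives $\xi_1^3P=(a\cdot\xi)P_1+P_2$, with $P_2$ independent of $a_1$. When $\xi_1\ne0$ we may choose $a_1$ so that $a\cdot\xi=0$, and (H2) shows that $P_2=0$. Since $\xi_1$ and $a\cdot\xi$ are coprime, $a\cdot\xi$ divides $P$.

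The quotient is a combination of monomials $a_ia_j\xi_l\xi_m$, so it equals $q(a\otimes\xi)$ for some quadratic form $q$. Hence $W_3-(\operatorname{tr}G)q$ vanishes on every $a\otimes\xi$. Polarize in $a$. ∎

Let $\mathcal B$ be the space of matrix-valued bilinear maps $B$ such that $B(a\otimes\xi,a'\otimes\xi)\xi=0$ for all $a,a',\xi$. By Lemma 3,
$$
\Sigma=q(\nabla u)I+B(\nabla u^s,\nabla u^s)+\Sigma_d+A(V)[V,V,V],\qquad B\in\mathcal B,\tag{6}
$$
where $\Sigma_d$ is a constant-coefficient bilinear expression in $U^d$ and $(U^s,U^d)$.

We have $\partial_lf=\omega_l\partial_rf+O(|\nabla_\perp f|)$ and $\partial_l\partial_mf=\omega_l\omega_m\partial_r^2f+O(|\nabla_\perp\nabla f|)$. Substituting these expansions, the purely radial terms vanish, and we obtain
$$
|\mathcal T(\nabla f,\nabla v,\nabla v)|\lesssim|\nabla_\perp f||\nabla v|^2+|\nabla f||\nabla_\perp v||\nabla v|,\tag{7}
$$
$$
|\operatorname{div}B(\nabla f,\nabla v)|\lesssim\langle r\rangle^{-1}\big(|Z^{\le1}f||Z^{\le1}\nabla v|+|Z^{\le1}\nabla f||Z^{\le1}v|\big),\qquad B\in\mathcal B.\tag{8}
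$$

### Local theory

Equation (1) depends on $\partial_G^2W(0)$ only through its values on rank-one matrices. We may therefore replace this quadratic form by the positive definite form
$$
c_*|G|^2+(c_1^2-c_*)(\operatorname{tr}G)^2+\tfrac12(c_2^2-c_*)|G-G^T|^2,\qquad c_*=\min(c_1^2,c_2^2).
$$
Then $(\nabla u,u_t)$ satisfies a hyperbolic system with symmetrizer $\operatorname{diag}(\partial_G^2W,I)$, coupled to the uniformly parabolic equation (5). We use the following standard facts about such systems.

- **(L1)** Data in $H^k$, $k\ge4$, that are small in $H^4$ have a unique local solution $U\in C_tH^k$. It continues as long as its $H^4$ norm stays small.
- **(L2)** For Schwartz data this solution is smooth in $t$ with values in the Schwartz class.
- **(L3)** Two solutions that are small in $H^4$ satisfy $\|(U-U')(t)\|_{L^2}\le Ce^{Ct}\|(U-U')(0)\|_{L^2}$.

Local existence and uniqueness are [4, Theorem 2.9]. Continuation follows from the usual $H^k$ energy estimate, whose constant depends only on $k$ and $\|U\|_{W^{2,\infty}}$. The energy estimate with the truncated weights $(\langle r\rangle/\langle r/R\rangle)^l$, $R\to\infty$, gives (L2). The $L^2$ estimate for the difference gives (L3).

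## 3. Norms and product estimates

In Sections 3–5, $(u,\vartheta)$ is a nonzero Schwartz solution on $[0,T]$. All time norms are taken over $[0,T]$, and all constants are independent of $T$.

Introduce the Fourier multipliers
$$
\rho=(-\Delta)^{1/2},\qquad\mu=\rho(1+\rho^2)^{-1/2},\qquad\chi=\mathbf 1_{\{\rho\le1\}},
$$
and set
$$
v_\alpha=(1-\chi\mathbb Q)Z^\alpha u,\qquad |v|_*=|\partial v|+\langle r\rangle^{-1}|v|,\qquad\bar\partial_\pm v=(v_t\pm\partial_rv,\nabla_\perp v).
$$
Call a measurable function $a:\mathbb R\to[0,1]$ a *profile* if $\int a\le1$. Define
$$
\Lambda[v]^2=\iint\langle r\rangle^{-4/3}|v|_*^2\,dx\,dt+\sup_{\pm,\ a\text{ profile}}\iint a(t\mp r)|\bar\partial_\pm v|^2\,dx\,dt .
$$
With sums over $|\alpha|\le N$, let
$$
E=\sum\|Z^\alpha U\|_{L^\infty L^2},\qquad D=\sum\big(\|\nabla Z^\alpha\vartheta\|_{L^2L^2}+\|\mu Z^\alpha U^d\|_{L^2L^2}\big),
$$
$$
\Lambda=\sum\Lambda[v_\alpha],\qquad X=E+D+\Lambda .
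$$

**Proposition 4.** *If $X$ is sufficiently small, then $X^2\lesssim\varepsilon^2+X^3$.*

We assume from now on that $X\le1$ is small. The quantity $D$ controls the $L^2L^2$ norms of
$$
\nabla\chi Z^\alpha U^d,\quad(1-\chi)Z^\alpha U^d,\quad\partial\mathbb Qv_\alpha,\quad\operatorname{div}v_\alpha\qquad(|\alpha|\le N),
$$
and of $\nabla Z^\beta U^d$ for $|\beta|\le N-1$.

Now use $Z^\alpha u^s=v_\alpha-\mathbb Qv_\alpha$, Hardy's inequality, and $\|\langle r\rangle^{-1/3}f\|_{L^2}^2\le\|f\|_{L^2}\|\langle r\rangle^{-2/3}f\|_{L^2}$. They give
$$
\|\langle r\rangle^{-2/3}f\|_{L^2L^2}+\|\langle r\rangle^{-1/3}f\|_{L^4L^2}\lesssim X\quad\text{for }f=|v_\alpha|_*\text{ and }f=Z^\alpha U^s,\ |\alpha|\le N.\tag{9}
$$
We measure source terms in the dual norm $\|F\|_Y=\|\langle r\rangle^{1/3}F\|_{L^{4/3}L^2}$.

For $j\ge1$ let $\mathcal A_j=\{j-1\le r<j\}$ and $[f]_k=\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^2(\mathcal A_j)}$. The dependence of $[f]_k$ on $j$ and $t$ is suppressed. Sobolev's inequality on the unit ball and on the cylinders $[j-1,j]\times\mathbb S^2$ gives
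$$
\|f\|_{L^\infty(\mathcal A_j)}\lesssim j^{-1}[f]_2,\qquad\|f\|_{L^4(\mathcal A_j)}\lesssim j^{-1/2}[f]_1.\tag{10}
$$
Consequently, for integers $0\le o_i\le N$ with $\sum o_i\le N+2$,
$$
\|f_1\cdots f_k\|_{L^2(\mathcal A_j)}\lesssim j^{1-k}\prod_i[f_i]_{N-o_i}.\tag{11}
$$
Indeed, if at most one $o_i$ exceeds $N-2$, put all factors but one in $L^\infty$. Otherwise $N=4$, two of the $o_i$ equal $3$, and the others vanish. In that case put those two factors in $L^4$.

The Leibniz and chain rules now give
$$
[f_1f_2]_N\lesssim j^{-1}[f_1]_N[f_2]_N,\qquad[A(V)f]_N\lesssim[f]_N,\tag{12}
$$
$$
\|Z^\alpha(f_1\nabla f_2)\|_{H^{-1}}\lesssim\big\|j^{-1}[f_1]_N[f_2]_N\big\|_{\ell^2_j}\qquad(|\alpha|\le N).\tag{13}
$$
In (13), the only term not directly covered by (11) is $f_1\nabla Z^\alpha f_2$. We write it as $\nabla(f_1Z^\alpha f_2)-(\nabla f_1)Z^\alpha f_2$.

Define
$$
m(t)=\sup_j\Big([\chi U^d]_N+[(1-\chi)U^d]_N+j^{-1/3}[U^s]_N+j^{-1}[u^s]_N\Big),
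$$
$$
d_j(t)=j^{-2/3}[U^s]_N+j^{-1}[U^d]_N+[\nabla U^d]_{N-1}+[\nabla\chi U^d]_N+[\nabla\vartheta]_N .
$$

**Lemma 5.** $\|m\|_{L^4_t}+\|d\|_{L^2_t\ell^2_j}\lesssim X$.

*Proof.* The bound for $d$ follows from (9), the definition of $D$, and Hardy's inequality for $\chi Z^\alpha U^d$.

For the first term of $m$, apply the trace inequality
$$
\int_{|x|=R}|f|^2\,dS\le2\|f\|_{L^2}\|\nabla f\|_{L^2}
$$
to $f=\chi Z^\alpha U^d$. It bounds the $L^4_t$ norm by $C(ED)^{1/2}$. The second term is $O(X)$ in $L^2_t\cap L^\infty_t$. The third is covered by (9).

For the fourth, take $f=Z^\alpha u^s$ and $R\ge1$. Since $r^{-4/3}$ is integrable on $[1,\infty)$, Cauchy–Schwarz gives
$$
\|f(R\,\cdot)\|_{L^2(\mathbb S^2)}\le\int_1^\infty\|\partial_rf(r\,\cdot)\|_{L^2(\mathbb S^2)}\,dr\lesssim\|\langle r\rangle^{-1/3}\nabla f\|_{L^2}.
$$
Also $\|f\|_{L^2(\mathcal A_1)}\lesssim\|f\|_{L^2(\mathbb S^2)}+\|\nabla f\|_{L^2(\mathcal A_1)}$. Now apply (9). ∎

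We record the immediate bounds
$$
[U^s]_N+[U^d]_N\lesssim\min(X,\ j^{1/3}m,\ jd_j),\qquad[\nabla U^s]_{N-1}+[\nabla U^d]_{N-1}\lesssim j^{2/3}d_j.\tag{14}
$$

## 4. The nonlinear terms

Let $h=\partial_G\Sigma(V)=\partial_G^2\widetilde W(V)$. This is a symmetric bilinear form on matrices, and $|h|\lesssim X\langle r\rangle^{-1}$. Call a vector field *negligible* if it equals $F+\nabla p$ with
$$
\|F\|_Y+\|p\|_{L^2H^1}\lesssim X^2 .
$$

**Lemma 6.** *Let $|\alpha|\le N$.*

*(a) We have*
$$
\|Z^\alpha(\Sigma,n,\Phi)\|_{L^2L^2}+\|\langle r\rangle Z^\alpha n\|_{L^\infty L^2}+\|\langle r\rangle Z^\alpha\Psi\|_{L^2L^2}+\|Z^\alpha g\|_{L^2H^{-1}}\lesssim X^2 .
$$

*(b) The field $\operatorname{div}(Z^\alpha\Sigma-h\nabla v_\alpha)$ is negligible.*

*(c) If $|\alpha|\le N-1$, then $\|\Box Z^\alpha u^s\|_Y\lesssim X^2$.*

*Proof.* (a) By (12) and (14),
$$
[\Sigma]_N+[n]_N\lesssim j^{-1}[U]_N^2\lesssim Xd_j,\qquad[\Phi]_N\lesssim Xd_j .
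$$
In each term of $Z^\alpha(\nabla\vartheta\otimes\nabla\vartheta)$, one factor carries at most $N-1$ fields. So (11) and (12) give $[\Psi]_N\lesssim j^{-1}[\vartheta]_N[\nabla\vartheta]_N\lesssim j^{-1}Xd_j$.

For $g$, apply (13) with $(f_1,f_2)$ equal to $(A(V)V,\nabla\vartheta)$, $(A(V)V,u_t)$ and $(A(V)\nabla\vartheta,V)$. In each case $j^{-1}[f_1]_N[f_2]_N\lesssim Xd_j$. Lemma 5 now proves (a).

(b) The space $\mathcal B$ is invariant under rotations. Hence
$$
Z[B(G,H)]=B(ZG,H)+B(G,ZH)+B'(G,H)\quad\text{with }B'\in\mathcal B .
$$
By (6), $Z^\alpha\Sigma-\Sigma'(V)Z^\alpha V$ is therefore a sum of terms of four types:

- (I) $q'(Z^\beta V,Z^{\beta'}V)I$, with $q'$ a scalar bilinear form;
- (II) $B'(\nabla Z^\beta u^s,\nabla Z^{\beta'}u^s)$, with $B'\in\mathcal B$;
- (III) bilinear expressions in $Z^\beta U^d$ and $Z^{\beta'}(U^s,U^d)$;
- (IV) $A(V)[Z^{\beta_1}V,\dots,Z^{\beta_k}V]$, with $k\ge3$.

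In each term, every factor carries at most $N-1$ fields, and there are at most $N$ fields in total.

The divergence of a term of type (I) is $\nabla p$, where $[p]_1\lesssim j^{-1}[U]_N^2\lesssim Xd_j$ by (11). It is thus negligible.

Let $F$ be the divergence of a term of one of the other types. By (11) and (14), together with (8) for type (II),
$$
\|F\|_{L^2(\mathcal A_j)}\lesssim
\begin{cases}
j^{-2}[u^s]_N[U^s]_N\lesssim j^{-2}(jm)(j^{2/3}d_j)&\text{for (II)},\\
j^{-1}\big(m\cdot j^{2/3}d_j+d_j\cdot j^{1/3}m\big)&\text{for (III)},\\
j^{-2}[V]_N^2[\nabla V]_{N-1}\lesssim j^{-2}X(j^{1/3}m)(j^{2/3}d_j)&\text{for (IV)}.
\end{cases}
$$
For (II), the orders in (11) are $|\beta|+1$ and $|\beta'|+1$; each is at most $N$, and their sum is at most $N+2$. All three bounds are $O(j^{-1/3}md_j)$. Hence
$$
\|F\|_Y\lesssim\|m\|_{L^4}\|d\|_{L^2\ell^2}\lesssim X^2 .
$$

It remains to treat
$$
\Sigma'(V)Z^\alpha V-h\nabla v_\alpha=\Sigma'(V)w,\qquad w=(\nabla\chi\mathbb QZ^\alpha u,\ Z^\alpha\vartheta).
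$$
Its divergence is $O(|\nabla V||w|+|V||\nabla w|)$. We have $[w]_0\lesssim m$ and $[\nabla w]_0\lesssim d_j$. So (10) and (14) again give the bound $j^{-1/3}md_j$ on $\mathcal A_j$.

(c) If $|\alpha|\le N-1$, then $Z^\alpha\Sigma$ is itself a sum of terms (I)–(IV). Thus $\operatorname{div}Z^\alpha\Sigma=F+\nabla p$ is negligible, and (3) gives $\Box Z^\alpha u^s=\mathbb PF$. The Riesz transforms are bounded on $L^2(\langle r\rangle^{2/3}dx)$, because this is an $A_2$ weight [10, Chapter V]. So $\mathbb P$ is bounded on $Y$. ∎

The next lemma constructs the ghost weights.

**Lemma 7.** *There are profiles $a_+,a_-$ such that, on $[0,T]\times\mathbb R^3$,*
$$
\langle r\rangle^2|\partial\nabla u^s|^2\lesssim X^2\big(a_+(t-r)+a_-(t+r)+\langle r\rangle^{-2}\big).
$$

*Proof.* Let $\phi$ be the vector of all components of $Z^\beta\nabla u^s$ with $|\beta|\le2$. Put $w_\pm=(\partial_t\mp\partial_r)(r\phi)$. Then
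$$
(\partial_t\pm\partial_r)w_\pm=r\Box\phi+r^{-1}\Delta_{\mathbb S^2}\phi .
$$
Choose a smooth function $\iota(r)\ge0$ that vanishes for $r\le1$ and equals $1$ for $r\ge2$. Set
$$
e_\pm(t,r)=\iota(r)\int_{\mathbb S^2}|w_\pm|^2d\omega,\qquad k_\pm=(\partial_t\pm\partial_r)e_\pm ,
$$
and extend both by zero to $r\le0$. Then $\int e_\pm(0,r)\,dr\lesssim X^2$. Since $N\geq 4$, (9) and Lemma 6(c) give
$$
\iint|k_\pm|\,dr\,dt\lesssim\iint|Z^{\le4}U^s|\big(|\Box\phi|+\langle r\rangle^{-2}|Z^{\le4}U^s|\big)\,dx\,dt\lesssim X^2 .
$$
Integration along characteristics yields $e_\pm(t,r)\le P_\pm(t\mp r)$, where
$$
P_\pm(s)=e_\pm(0,\mp s)+\int_0^T|k_\pm(t',\pm(t'-s))|\,dt',\qquad\int_{\mathbb R}P_\pm\le C_1X^2 .
$$

Apply Sobolev's inequality on $\mathbb S^2$ to control the $t$ and $r$ derivatives of $r\nabla u^s$. For the remaining terms use $|Z^{\le1}\nabla u^s|\lesssim X\langle r\rangle^{-1}$. For $r\ge2$ this gives
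$$
r^2|\partial\nabla u^s|^2\lesssim P_+(t-r)+P_-(t+r)+X^2\langle r\rangle^{-2}.
$$
By (10), we also have $\langle r\rangle|\partial\nabla u^s|\lesssim X$ everywhere. So we may take $a_\pm=\min\{1,P_\pm/(C_1X^2)\}$. ∎

**Lemma 8.** *For $v=v_\alpha$ with $|\alpha|\le N$, and for every profile $a$,*
$$
\iint\Big(|(\partial h)(\nabla v,\nabla v)|+a(t\mp r)\,|h(\nabla v,\nabla v)|\Big)dx\,dt\lesssim X^3 .
$$

*Proof.* Put $V^d=(\nabla\mathbb Qu,\vartheta)$. By Lemma 3,
$$
h(J,J)=\mathcal T(\nabla u^s,J,J)+(\operatorname{tr}J)A_1[V,J]+A_2[V^d,J,J]+A(V)[V,V,J,J],
$$
where $A_1$ and $A_2$ have constant coefficients. By (10), and by (5) for $\vartheta_t$,
$$
|V|+|\partial V|\lesssim X\langle r\rangle^{-1},
$$
$$
|V^d|+|\partial V^d|+|\nabla_\perp u^s|+|\nabla_\perp\partial u^s|\lesssim m\langle r\rangle^{-1}+X\langle r\rangle^{-2}.
$$
Apply (7) with $f=u^s$ and with $f=\partial u^s$, and use Lemma 7. The integrand is then bounded by a constant times
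$$
\big(m\langle r\rangle^{-1}+X\langle r\rangle^{-2}\big)|\nabla v|^2+X\langle r\rangle^{-1}|\nabla v|\Big(|\operatorname{div}v|+\big(a+a_+^{1/2}+a_-^{1/2}\big)|\nabla_\perp v|\Big).
$$
The expression in the last large parentheses has $L^2L^2$ norm $O(D+\Lambda)$. Also,
$$
\iint m\langle r\rangle^{-1}|\nabla v|^2\le\|m\|_{L^4}\|\langle r\rangle^{-1/3}\nabla v\|_{L^4L^2}\|\langle r\rangle^{-2/3}\nabla v\|_{L^2L^2}.
$$
The lemma follows from (9) and Lemma 5. ∎

## 5. Proof of Proposition 4

Put $\mathcal R=(\varepsilon^2+X^3)^{1/2}$, so that $X^2\le\mathcal R$. Fix $|\alpha|\le N$, and write $v=v_\alpha$ and $\tau=(1-\chi)Z^\alpha\vartheta$.

By Lemma 6(a), the field
$$
\chi\mathbb Q\operatorname{div}Z^\alpha\Sigma=\nabla\big(\chi\Delta^{-1}\operatorname{div}\operatorname{div}Z^\alpha\Sigma\big)
$$
is negligible. Hence (3), (5) and Lemma 6(b) give
$$
\Box v-\lambda\nabla\operatorname{div}v+\gamma\nabla\tau=\operatorname{div}(h\nabla v)+F+\nabla p,\qquad\|F\|_Y+\|p\|_{L^2H^1}\lesssim X^2,\tag{15}
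$$
$$
\tau_t-\kappa\Delta\tau+\gamma\operatorname{div}v_t=(1-\chi)Z^\alpha g .\tag{16}
$$
Note that $\|\tau\|_{L^2H^1}\lesssim D$.

### Step 1. Energy of the shear part and of the high frequencies

Multiply (15) by $v_t$ and (16) by $\tau$, and add. The coupling terms cancel, leaving
$$
\begin{aligned}
&\frac12\frac d{dt}\int\Big(|\partial v|^2+\lambda(\operatorname{div}v)^2+h(\nabla v,\nabla v)+\tau^2\Big)+\kappa\int|\nabla\tau|^2\\
&\qquad=\int\Big(\tfrac12h_t(\nabla v,\nabla v)+F\cdot v_t+\nabla p\cdot\mathbb Qv_t+\tau Z^\alpha g\Big).
\end{aligned}
$$
The energy is coercive, because $\lambda>-1$, $\|\operatorname{div}v\|_{L^2}\le\|\nabla v\|_{L^2}$, and $h$ is small. The time integral of each term on the right is $O(X^3)$. This follows respectively from Lemma 8, (9), the definition of $D$, and Lemma 6(a). Thus
$$
\|(\partial v,\tau)\|_{L^\infty L^2}+\|\nabla\tau\|_{L^2L^2}\lesssim\mathcal R.\tag{17}
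$$

### Step 2. Energy of the low dissipative frequencies

Define
$$
y=\rho^{-1}\operatorname{div}Z^\alpha u_t,\qquad z=c\operatorname{div}Z^\alpha u,\qquad s=Z^\alpha\vartheta+\chi Z^\alpha n .
$$
Use (3), the low frequencies of (4), and the high frequencies of (5). We obtain
$$
y_t=\rho(-cz+\gamma s+\sigma_1),\qquad z_t=c\rho y,\qquad s_t=\rho(-\kappa\rho s-\gamma y+\sigma_2),\tag{18}
$$
where
$$
\sigma_1=\rho^{-2}\operatorname{div}\operatorname{div}Z^\alpha\Sigma-\gamma\chi Z^\alpha n,
$$
$$
\sigma_2=\rho^{-1}\big[\chi Z^\alpha(\operatorname{div}\Phi+\Psi-\kappa\Delta n)+(1-\chi)Z^\alpha g\big].
$$
Lemma 6(a) and the dual Hardy inequality $\|\rho^{-1}f\|_{L^2}\le2\|rf\|_{L^2}$ give $\|(\sigma_1,\sigma_2)\|_{L^2L^2}\lesssim X^2$. By (18),
$$
\frac12\frac d{dt}\|\chi(y,z,s)\|_{L^2}^2+\kappa\|\rho\chi s\|_{L^2}^2=\langle\sigma_1,\rho\chi y\rangle+\langle\sigma_2,\rho\chi s\rangle.\tag{19}
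$$
The correction $\chi Z^\alpha n$ is $O(X^2)$ in $L^\infty L^2\cap L^2H^1$. In particular $\|\rho\chi(y,s)\|_{L^2L^2}\lesssim X$, so the right side of (19) integrates to $O(X^3)$. Combining this with (17) gives
$$
\|Z^\alpha U\|_{L^\infty L^2}+\|\nabla Z^\alpha\vartheta\|_{L^2L^2}+\|(y,z,s)\|_{L^\infty L^2}+\|\rho s\|_{L^2L^2}\lesssim\mathcal R.\tag{20}
$$
In particular, $E\lesssim\mathcal R$.

### Step 3. Dissipation of the pressure waves

Let $\nu=\rho(1+\rho^2)^{-1}$. This multiplier is bounded, and $\nu\rho=\mu^2$. From (18),
$$
\frac d{dt}\langle\nu s,y\rangle=-\gamma\|\mu y\|_{L^2}^2+\langle\mu(\sigma_2-\kappa\rho s),\mu y\rangle+\langle\mu s,\mu(\gamma s-cz+\sigma_1)\rangle,
$$
$$
\frac d{dt}\langle\nu y,z\rangle=-c\|\mu z\|_{L^2}^2+c\|\mu y\|_{L^2}^2+\langle\mu(\gamma s+\sigma_1),\mu z\rangle .
$$
Integrate the first identity and then the second. Using (20) and $\mu\le\min(1,\rho)$, we find
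$$
\|\mu(y,z)\|_{L^2L^2}^2\lesssim\mathcal R^2+\mathcal RD .
$$
The Fourier transforms of $(y,z)$ and $\partial\mathbb QZ^\alpha u$ have comparable moduli. Summing over $\alpha$ and using (20) again gives $D^2\lesssim\mathcal R^2+\mathcal RD$. Therefore $D\lesssim\mathcal R$.

### Step 4. Local energy and ghost weights

We use multipliers $Mv=bv_t+\zeta\cdot\nabla v+\psi v$ of two kinds.

*The Morawetz multiplier.* Take $b=0$, $\psi=\varphi(r)/r$ and $\zeta=\psi x$, where $\varphi(r)=1-(1+r)^{-1/3}$. Integration by parts gives
$$
\int\Box v\cdot Mv=\frac d{dt}\int v_t\cdot Mv+\int\Big[\frac{\varphi'}2\big(|v_t|^2+|\partial_rv|^2\big)+\Big(\frac\varphi r-\frac{\varphi'}2\Big)|\nabla_\perp v|^2-\frac{\varphi''}{2r}|v|^2\Big].\tag{21}
$$
Since $\varphi/r\ge\varphi'=\frac13(1+r)^{-4/3}$, the last integrand is $\gtrsim\langle r\rangle^{-4/3}|v|_*^2$.

*The ghost multipliers.* For a profile $a$, take $\zeta=0$, $\psi=0$ and $b=\int_{t\mp r}^\infty a$. Writing $a=a(t\mp r)$, we have $b_t=-a$ and $\nabla b=\pm a\omega$. Therefore
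$$
\int\Box v\cdot Mv=\frac12\frac d{dt}\int b|\partial v|^2+\frac12\int a|\bar\partial_\pm v|^2.\tag{22}
$$

In both cases $b,\zeta,\psi$ are uniformly bounded and uniformly Lipschitz, and $|Mv|\lesssim|v|_*$. By Hardy's inequality, the time boundary terms in (21) and (22) are $O(E^2)$. We estimate $\iint\Box v\cdot Mv$ using (15).

Put
$$
J_0=\nabla Mv-(b\partial_t+\zeta\cdot\nabla)\nabla v,\qquad J=J_0-\tfrac12(b_t+\operatorname{div}\zeta)\nabla v .
$$
For the Morawetz multiplier, $|J_0|+|J|\lesssim\langle r\rangle^{-1}|v|_*$. For a ghost multiplier,
$$
J_0=\pm a\,v_t\otimes\omega=-a\nabla v+O(a|\bar\partial_\pm v|).
$$
Setting $a=0$ in the Morawetz case, we thus have in both cases
$$
\|J_0+a\nabla v\|_{L^2L^2}+\|J+\tfrac a2\nabla v\|_{L^2L^2}\lesssim\Lambda,\qquad\|(\operatorname{tr}J_0,\operatorname{tr}J)\|_{L^2L^2}\lesssim D+\Lambda.\tag{23}
$$
For any symmetric bilinear form $H(t,x)$ on matrices, integration by parts gives
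$$
\begin{aligned}
-\int\operatorname{div}(H\nabla v)\cdot Mv={}&\frac12\frac d{dt}\int bH(\nabla v,\nabla v)\\
&-\frac12\int(bH_t+\zeta\cdot\nabla H)(\nabla v,\nabla v)+\int H(\nabla v,J).
\end{aligned}\tag{24}
$$

There are four contributions from (15).

1. For $\lambda\nabla\operatorname{div}v$, use (24) with $H(G,G')=\lambda\operatorname{tr}G\operatorname{tr}G'$. By (23), the contribution is $O(E^2+D(D+\Lambda))$.

2. For $\operatorname{div}(h\nabla v)$, use (24) with $H=h$, and split $J=-\frac a2\nabla v+(J+\frac a2\nabla v)$. Lemma 8, (23) and $\|h\nabla v\|_{L^2L^2}\lesssim X^2$ give $O(X^3)$.

3. The term $F$ contributes $O(X^3)$, by (9).

4. For $\nabla(p-\gamma\tau)$, integrate by parts and use
$$
\operatorname{div}Mv=b\operatorname{div}\mathbb Qv_t+\zeta\cdot\nabla\operatorname{div}v+\operatorname{tr}J_0 .
$$
Bounded Lipschitz functions are multipliers on $H^{-1}$, so $\|\operatorname{div}Mv\|_{L^2H^{-1}}\lesssim D+\Lambda$. The contribution is $O((X^2+D)(D+\Lambda))$.

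Taking the supremum over profiles and summing over $\alpha$, we obtain
$$
\Lambda^2\lesssim E^2+D^2+D\Lambda+X^3 .
$$
Since $E+D\lesssim\mathcal R$, it follows that $\Lambda\lesssim\mathcal R$. This proves Proposition 4. ∎

## 6. Proof of Theorem 1

**Global existence.** First take Schwartz data. The quantity $X(T)$ is continuous in $T$; for the supremum over profiles this holds because $0\le a\le1$. Also $X(0)=\varepsilon$. Proposition 4 and a continuity argument give $X(T)\le C\varepsilon$ throughout the interval of existence. By (L1) and (L2), the solution is global. The bound (2) follows, since $\|U\|_{L^\infty}\lesssim\sup_jd_j$ by (10) and (14).

Now consider general data. Functions whose Fourier transforms lie in $C_c^\infty(\mathbb R^3\setminus\{0\})$ are dense for the norm $\|\cdot\|_N$. To see this, cut off radially in frequency and then mollify along rotations and dilations. The projection of matrix fields onto gradients preserves this class and commutes with $Z$. So the given data are a limit of Schwartz data in $\|\cdot\|_N$.

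By (L3) and interpolation, the corresponding solutions converge in $C([0,T];H^{N-1})$ for every $T$. The limit solves (1) and inherits (2). By (L1) and (L3), it is unique and belongs to $C([0,\infty);H^N)$.

By weak compactness, the following facts with $\alpha=0$ also pass to the limit on $[0,\infty)$: the bound for $D$, the system (18), and
$$
\|\Box u^s\|_Y+\|(\sigma_1,\sigma_2)\|_{L^2L^2}+\|\langle r\rangle n\|_{L^\infty L^2}\lesssim\varepsilon^2 .
$$

**Scattering of the shear part.** Let $\phi$ be a free wave. Identity (21) and the interpolation used in (9) give $\|\langle r\rangle^{-1/3}\partial\phi\|_{L^4L^2}\lesssim\|\partial\phi(0)\|_{L^2}$. Therefore
$$
\Big|\Big[\int\partial u^s\cdot\partial\phi\Big]_{t_1}^{t_2}\Big|=\Big|\int_{t_1}^{t_2}\!\!\int\Box u^s\cdot\phi_t\Big|\lesssim\|\mathbf 1_{[t_1,t_2]}\Box u^s\|_Y\,\|\partial\phi(0)\|_{L^2}.
$$
By duality, the Cauchy data of $u^s(t)$, pulled back to time $0$ by the free flow, converge in the energy space as $t\to\infty$. The limit defines a divergence-free free wave $u_+$ such that
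$$
\|\partial(u^s-u_+)(t)\|_{L^2}\to0,\qquad\|\partial(u^s-u_+)(0)\|_{L^2}\lesssim\varepsilon^2 .
$$
The free flow commutes with $Z$, so $\sup_t\|\partial u_+(t)\|_N\lesssim\varepsilon$.

**Decay of the dissipative part.** Let $\chi_\delta=\mathbf 1_{\{\rho\le\delta\}}$ with $0<\delta\le1$. The function $\|(1-\chi_\delta)U^d(t)\|_{L^2}$ is square integrable by (2). It is also Lipschitz, because the equations bound $\partial_tU$ in $L^2$. Hence it tends to $0$ as $t\to\infty$.

Identity (19), with $\chi_\delta$ in place of $\chi$, gives
$$
\sup_t\|\chi_\delta(y,z,s)\|_{L^2}^2\le\|\chi_\delta(y,z,s)(0)\|_{L^2}^2+C\varepsilon\|\chi_\delta(\sigma_1,\sigma_2)\|_{L^2L^2}.
$$
The right side tends to $0$ as $\delta\to0$. In addition, $\|\chi_\delta n\|_{L^2}\le\delta\|\rho^{-1}n\|_{L^2}\lesssim\delta\varepsilon^2$. It follows that $\|U^d(t)\|_{L^2}\to0$.

Thus $U-(\partial u_+,0)$ tends to $0$ in $L^2$ and is bounded in $\|\cdot\|_N$. The fields $Z$ are skew-adjoint, so $\|f\|_k^2\lesssim\|f\|_{k-1}\|f\|_{k+1}$. This gives convergence in $\|\cdot\|_{N-1}$. ∎

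## 7. Proof of Theorem 2

Let $S=t\partial_t+x\cdot\nabla$. Let this field act on $u$ as $S-1$, so that $\partial(S-1)u=S\partial u$. Repeat Sections 3–5 with $\Gamma$ in place of $Z$ and $\mathcal E(0)$ in place of $\varepsilon$. In all the norms, apply the multipliers $\chi$ and $\mu$ after $\Gamma^\alpha$.

The fields $\Gamma$ commute with $\mathbb P$ and $\mathbb Q$, obey the Leibniz rule, and have commutators with $\nabla$ in the span of $\nabla$. Hence Sections 3 and 4 are unchanged.

We have $(S+1)\partial=\partial S$ and $(S+1)\Delta=\Delta(S-1)$. So the commuted form of (3) is unchanged. The commuted forms of (4) and (5) acquire lower-order copies of their nonlinear terms, which are covered by Lemma 6(a). They also acquire linear terms $\Delta\Gamma^\beta\vartheta$ with $|\beta|<|\alpha|$.

In Steps 1 and 2, these linear terms contribute at most
$$
C\sum_{|\beta|<|\alpha|}\|\nabla\Gamma^\beta\vartheta\|_{L^2L^2}\big(\|\nabla\Gamma^\alpha\vartheta\|_{L^2L^2}+X^2\big).
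$$
Young's inequality and induction on $|\alpha|$ give (20) again. In Step 3 they add to $\sigma_2$ a term that is $O(\mathcal R)$ in $L^2L^2$, which is all that step requires. Step 4 is unchanged.

Thus $X^2\lesssim\mathcal E(0)^2+X^3$, and the continuity argument finishes the proof. ∎
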